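\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Div{Div}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\Nil{Nil}

\def\bQ{{\mathbf{Q}}} \def\bZ{{\mathbf{Z}}} \def\bF{{\mathbf{F}}} \def\bP{{\mathbf{P}}}
\def\cO{{\mathcal{O}}} \def\cL{{\mathcal{L}}} \def\cD{{\mathcal{D}}} \def\cC{{\mathcal{C}}}
\def\cT{{\mathcal{T}}} \def\cN{{\mathcal{N}}} \def\cH{{\mathcal{H}}} \def\cF{{\mathcal{F}}}
\def\fX{{\mathfrak{X}}} \def\fS{{\mathfrak{S}}}
\def\rH{{\rm H}} \def\rR{{\rm R}}
\def\can{{\rm can}} \def\crys{{\rm crys}}

\renewcommand{\labelenumi}{(\roman{enumi})}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
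\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition*}{Definition}
\newtheorem*{question*}{Question}

\begin{document}

\title{Curves on ordinary K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on an ordinary K3 surface in characteristic $p$, the dimension of a family of curves is at most the $p$-rank of the normalization of its general member. It follows that curves of geometric genus $g$ move in dimension exactly $g$, that all $p$-rank strata have the expected dimension, and that every curve lifts, together with its normalization, to the canonical lift of the surface. There is no restriction on $p$, on the class of the curves, or on their singularities.

The underlying inequality holds for divisors on any smooth projective variety whose middle cohomology contains a unit root.
\end{abstract}

\maketitle

\section*{Introduction}

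\subsection*{Statement of the main results}
Let $k$ be an algebraically closed field of characteristic $p>0$. A K3 surface $X$ over $k$ is \emph{ordinary} when Frobenius does not kill $\rH^2(X,\cO_X)$, or equivalently, when the \'etale cohomology group $\rH^2(X,\bQ_p)$ is non-zero. By Nygaard \cite{Nygaard}, it then has a projective canonical lift $X_\can$ over $W(k)$, to which every line bundle $L$ has a unique extension $L_\can$. Taelman \cite{Taelman} used this lift to describe ordinary K3 surfaces over finite fields, with their Picard groups and ample cones, in terms of lattices. In this paper we pass from divisor classes to the curves themselves.

For a line bundle $L$ on $X$ and an integer $g\geq 0$, let $V_g(X,L)$ be the moduli space of maps $D\to X$, with $D$ a smooth connected projective curve of genus $g$, that are birational onto a member of $|L|$. Its points are the integral curves in $|L|$ of geometric genus $g$. See \S~\ref{sec:moduli} for details.

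In characteristic zero these spaces are of pure dimension $g$, see for example \cite{DedieuSernesi}. The proof of the upper bound uses generic smoothness to attach a non-zero differential on $D$ to a general direction in which the curve moves. In characteristic $p$ this breaks down, because a curve can move with its entire first-order deformation concentrated at its cusps. The conclusion can fail too: a unirational K3 surface carries arbitrarily large families of rational curves. Supersingular Kummer surfaces are examples \cite{Shioda}, and by a recent theorem of Zou \cite{Zou} so are all supersingular K3 surfaces of Artin invariant at most $9$.

We show that this never happens on an ordinary K3 surface, and that the dimension is in fact governed by a finer invariant than the genus.

\begin{definition*}
The \emph{$p$-rank} of a proper $k$-scheme $D$ of dimension $r$ is
\[
	s(D) := \dim_{\bF_p} \rH^r(D,\bF_p).
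\]
\end{definition*}

For a smooth curve of genus $g$ this is the $p$-rank of the Jacobian. It lies between $0$ and $g$, and equals $g$ precisely if the curve is ordinary.

\begin{bigthm}\label{bigthm:severi}
Let $X$ be an ordinary K3 surface over $k$, let $L$ be a line bundle on $X$, and let $g\geq 0$.
\begin{enumerate}
\item If non-empty, $V_g(X,L)$ is a local complete intersection of pure dimension $g$, and the curve $D$ is ordinary on a dense open subset.
\item For $0\leq j\leq g$ the locus in $V_g(X,L)$ where $s(D)\leq j$ is closed, and is either empty or of pure dimension $j$.
\end{enumerate}
\end{bigthm}

For example, a linear system contains only finitely many integral curves whose normalization has $p$-rank $0$. Thus supersingular curves of any genus are rigid, just as rational curves are. Part (i) also says that the relative Jacobian of the integral curves in $|L|$ is $\delta$-regular in the sense of Ng\^o \cite{Ngo}.

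Our second result says that the canonical lift accounts for all curves on $X$.

\begin{bigthm}\label{bigthm:lifting}
Let $X$ be an ordinary K3 surface over $k$. Then $V_g(X_\can,L_\can)$ is flat over $W(k)$ for all $L$ and $g$. In particular, if $f\colon D\to X$ is the normalization of an integral curve on $X$, then there exist a discrete valuation ring $\cO$, finite and flat over $W(k)$, a smooth projective curve $\cD$ over $\cO$, and a map $\cD\to X_\can\otimes\cO$ that reduces to $f$ and whose generic fiber is birational onto its image.
\end{bigthm}

The same holds for any projective lift of $X$ to which $L$ extends, see Theorem~\ref{thm:flat}.

For complete linear systems, where the members may be reducible or non-reduced, we can moreover show that every $p$-rank occurs.

\begin{bigthm}\label{bigthm:linear}
Let $X$ be an ordinary K3 surface over $k$, and $L$ a non-trivial line bundle with $r:=\dim|L|\geq 0$. Then for $0\leq j\leq r$ the set of $C\in|L|$ with $s(C)=j$ is non-empty and of pure dimension $j$. The members of $p$-rank $0$ form the support of a natural effective zero-cycle of degree
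\[
	(r+1)(p-1)(p^2-1)\cdots(p^r-1).
\]
\end{bigthm}

For an elliptic pencil, this number is the degree $2(p-1)$ of the Hasse invariant.

The closest earlier results that we know of are the following. The bound $\dim V_g(X,L)\leq g$ holds in any characteristic at unramified maps, and for $g\leq 1$ on K3 surfaces that are not uniruled; see Chen, Gounelas and Liedtke \cite{CGL}, whose main theorem on curves of higher genus is proved in characteristic zero. The lifting of rational curves is due to Bogomolov, Hassett and Tschinkel \cite{BHT}, and was developed further in \cite{LiLiedtke} and \cite{CGL}. Illusie \cite{IllusieOrdinary} proved that general complete intersections are ordinary, and Faber and van der Geer \cite{FvdG} that the $p$-rank strata of the moduli space of curves have the expected dimension. Both proofs go by degeneration. In Theorems \ref{bigthm:severi} and \ref{bigthm:linear} the surface is fixed, and need not be general in any moduli space.

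\subsection*{About the proofs}
All three theorems rest on one inequality, which is not specific to K3 surfaces, or even to surfaces.

\begin{bigthm}\label{bigthm:inequality}
Let $X$ be a smooth connected projective variety of dimension $n\geq 1$ over $k$ with $\rH^n(X,\bQ_p)\neq 0$. Let $V$ be an irreducible variety, $\pi\colon\cD\to V$ a projective morphism, and $f\colon\cD\to X$ a morphism. Assume that
\begin{enumerate}
\item for every $v\in V(k)$, both $\cD_v$ and $f(\cD_v)$ are irreducible of dimension $n-1$,
\item the map $v\mapsto f(\cD_v)$ has finite fibers.
\end{enumerate}
Then $\dim V\leq s(\cD_v)$ for all $v$ in a dense open subset of $V$.
\end{bigthm}

If $X$ is defined over a finite field, then the hypothesis on $X$ says that some eigenvalue of Frobenius on the middle cohomology is a $p$-adic unit. It holds, for instance, for ordinary abelian varieties.

To prove Theorem \ref{bigthm:inequality}, put $d=\dim V$. The $d$-fold fiber product $Y$ of $\cD$ over $V$ dominates $X^d$, and has the same dimension. A non-zero class $a\in\rH^n(X,\bQ_p)$ gives a class $a^{\otimes d}$ on $X^d$. This class survives pull-back to a compactification of $Y$, however inseparable the map may be. Since $p$-torsion cohomology vanishes above the dimension, it has to come from $\rH^{n-1}(\cD_v)^{\otimes d}$. The degrees $n$ and $n-1$ have opposite parity, so the symmetry of $a^{\otimes d}$ forces it to come from alternating tensors. These exist only if $d\leq s(\cD_v)$.

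The use of symmetric powers goes back to Mumford \cite{MumfordCycles}. That the slope $<1$ part of cohomology can stand in for holomorphic forms is familiar from work of Esnault \cite{Esnault}, and of Patakfalvi and Zdanowicz \cite{PZ} on uniruledness.

The matching lower bounds come from two known principles: semi-regularity, as in \cite{Bloch,Ran,BHT,CGL}, and Oort's purity of the $p$-rank stratification \cite{Oort}. We include proofs of the versions that we need. The degree in Theorem \ref{bigthm:linear} is computed in the same way as van der Geer's class of the $p$-rank $0$ locus in the moduli space of abelian varieties \cite{vdG}.

\subsection*{A question}
The bound by the $p$-rank is false without ordinarity. Let $p$ be odd, and let $E_1$ be an ordinary and $E_2$ a supersingular elliptic curve. The Kummer surface of $E_1\times E_2$ has height $2$ and carries a pencil with general member $E_2$. For the bound by the genus, we have not been able to settle the remaining non-supersingular cases.

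\begin{question*}
Is $\dim V_g(X,L)\leq g$ for every K3 surface $X$ of finite height $h\geq 2$?
\end{question*}

Our method gives nothing here. For such $X$ and $d\geq 2$, all slopes of $\rH^{2d}_\crys(X^d)$ are at least $1$.

\section{$p$-adic \'etale cohomology in top degree}

In this section and the next, schemes are separated and of finite type over $k$. We write $\Lambda_m:=\bZ/p^m\bZ$. For proper $Y$ we put $\rH^i(Y,\bZ_p):=\lim_m\rH^i(Y,\Lambda_m)$ and $\rH^i(Y,\bQ_p):=\rH^i(Y,\bZ_p)\otimes\bQ$.

\subsection{Torsion coefficients}
The following results of \cite{SGA4} are valid for torsion sheaves of any order, including powers of $p$: constructibility of higher direct images under proper maps (XIV, 1.1), and the Leray spectral sequence, base change and the K\"unneth formula for cohomology with compact support (XVII, \S~5). In addition, for every sheaf of $\Lambda_m$-modules $\cF$ on $Y$ we have
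\begin{equation}\label{eq:vanishing}
	\rH^i_c(Y,\cF)=0\quad\text{for all $i>\dim Y$}.
\end{equation}
This is \cite[X, 5.2]{SGA4}, applied to a compactification of $Y$.

\begin{lemma}\label{lemma:top}
Let $D$ be a proper scheme of dimension $r$.
\begin{enumerate}
\item For $m'\leq m$ we have $\rH^r(D,\Lambda_m)\otimes\Lambda_{m'}=\rH^r(D,\Lambda_{m'})$. In particular, the $\Lambda_m$-module $\rH^r(D,\Lambda_m)$ is generated by $s(D)$ elements.
\item For $d\geq 1$ the cup product is an isomorphism
\[
	\rH^r(D,\Lambda_m)^{\otimes d}\longrightarrow\rH^{dr}(D^d,\Lambda_m).
\]
Under it, an element $\sigma$ of the symmetric group $\fS_d$ acts as $\sgn(\sigma)^r$ times the corresponding permutation of the tensor factors. The same holds with $\bZ_p$ in place of $\Lambda_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{eq:vanishing}) the functor $\rH^r(D,-)$ is right exact on sheaves of $\Lambda_m$-modules. This gives the equality in (i), and the bound on generators follows from Nakayama's lemma.

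The K\"unneth formula identifies $\rR\Gamma(D^d,\Lambda_m)$ with the $d$-th derived tensor power of $\rR\Gamma(D,\Lambda_m)$. The latter complex has no cohomology above degree $r$, whence the isomorphism in (ii). The sign comes from the graded commutativity of the cup product. By (i), the $\bZ_p$-module $\rH^r(D,\bZ_p)$ is finitely generated and reduces modulo $p^m$ to $\rH^r(D,\Lambda_m)$, so we may pass to the limit.
\end{proof}

\subsection{Rational coefficients}

\begin{lemma}\label{lemma:injective}
Let $\varphi\colon Y\to Z$ be a surjective morphism of projective schemes, with $Z$ smooth and connected. Then $\varphi^\ast\colon\rH^i(Z,\bQ_p)\to\rH^i(Y,\bQ_p)$ is injective for all $i$.
\end{lemma}

\begin{proof}
We may precompose $\varphi$ with an alteration \cite{deJong} of a component of $Y$ dominating $Z$, and so assume that $Y$ is smooth, projective and connected. For such varieties $\rH^i(-,\bQ_p)$ is, functorially, the space of Frobenius invariants in $\rH^i_\crys(-/W(k))\otimes\bQ$, see \cite[II, \S~5]{IllusieDRW}. In any Weil cohomology theory, pull-back along a surjective map of smooth projective varieties is injective \cite[Prop.~1.2.4]{Kleiman}.
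\end{proof}

\section{Families of divisors}

In this section we prove Theorem \ref{bigthm:inequality}, and keep its notation and hypotheses. Put $d:=\dim V$. There is nothing to prove if $d=0$, so let $d\geq 1$.

We may replace $V$ by a dense open subset. Using generic flatness and the constructibility of $\rR^{n-1}\pi_\ast\bF_p$, we therefore assume that $V$ is affine, that $\pi$ is flat, and that $s(\cD_v)$ takes the same value $s$ for all $v\in V(k)$.

\subsection{Divisors through general points}
Let $Y_j$ be the $j$-fold fiber product of $\cD$ over $V$, with $Y_0=V$. The map $Y_j\to V$ is flat, and its closed fibers are irreducible of dimension $j(n-1)$. Hence $Y_j$ is irreducible of dimension $d+j(n-1)$. The map $f$ induces maps $f_j\colon Y_j\to X^j$.

\begin{lemma}\label{lemma:dominant}
The map $f_j$ is dominant for $0\leq j\leq d$.
\end{lemma}

\begin{proof}
This is clear for $j=0$. Assume that it holds for some $j<d$. Let $U\subset Y_j$ be the open subset on which $Y_j\to V\times X^j$ is quasi-finite. It is non-empty by hypothesis (i), so $f_j(U)$ is dense in $X^j$.

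Let $x\in f_j(U)$ be a closed point. The fiber of $U$ over $x$ has dimension at least $\dim Y_j-jn=d-j\geq 1$, and is quasi-finite over $V$. Hence $x\in f(\cD_v)^j$ for infinitely many $v$. For each of these, the image of $f_{j+1}$ contains $\{x\}\times f(\cD_v)$. By hypothesis (ii) infinitely many distinct divisors $f(\cD_v)$ occur, so their union is dense in $X$. The closure of the image of $f_{j+1}$ thus contains $\{x\}\times X$ for a dense set of points $x\in X^j$.
\end{proof}

\subsection{The action of the symmetric group}
Write $Y:=Y_d$, so that $\dim Y=dn$. The group $\fS_d$ acts on $Y$ over $V$. On the cohomology of any scheme with an action of $\fS_d$, consider the operator
\[
	e:=\sum_{\sigma\in\fS_d}\sgn(\sigma)^n\,\sigma^\ast.
\]

\begin{proposition}\label{prop:killed}
If $s<d$, then $e$ vanishes on $\rH^{dn}_c(Y,\Lambda_m)$ for every $m$.
\end{proposition}

\begin{proof}
Let $\rho\colon Y\to V$ be the projection. By (\ref{eq:vanishing}) and proper base change, the group $\rH^i_c(V,\rR^j\rho_\ast\Lambda_m)$ vanishes if $i>d$ or $j>d(n-1)$. The Leray spectral sequence therefore gives an $\fS_d$-equivariant isomorphism
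\[
	\rH^{dn}_c(Y,\Lambda_m)\cong\rH^d_c\big(V,\,\rR^{d(n-1)}\rho_\ast\Lambda_m\big).
\]
It suffices to show that $e$ vanishes on the constructible sheaf $\rR^{d(n-1)}\rho_\ast\Lambda_m$, and this can be checked at closed points.

By Lemma \ref{lemma:top}, the stalk at $v$ is $M^{\otimes d}$, where $M=\rH^{n-1}(\cD_v,\Lambda_m)$ has generators $m_1,\ldots,m_s$. Since $\sgn^n\cdot\sgn^{n-1}=\sgn$, the operator $e$ acts on this stalk as the signed sum of all permutations of the factors. The tensors $m_{i_1}\otimes\cdots\otimes m_{i_d}$ generate $M^{\otimes d}$. As $s<d$, each of them has a repeated factor and so is fixed by a transposition. The terms of its signed sum then cancel in pairs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bigthm:inequality}]
Choose a projective compactification $\bar V$ of $V$ and a closed immersion $\cD\subset\bP^N\times V$ over $V$. Let $\bar\cD$ be the closure of the graph of $f$ in $\bP^N\times\bar V\times X$, and let $\bar Y$ be the closure of $Y$ in $\bar\cD^{\,d}$. Then $\bar Y$ is projective, contains $Y$ as a dense open subset, and is stable under $\fS_d$. The map $f_d$ extends to an equivariant map
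\[
	\varphi\colon\bar Y\longrightarrow X^d,
\]
which is surjective by Lemma \ref{lemma:dominant}.

Assume that $s<d$. The boundary $\bar Y\setminus Y$ has dimension less than $dn$, so by (\ref{eq:vanishing}) the map
\[
	\rH^{dn}_c(Y,\Lambda_m)\longrightarrow\rH^{dn}(\bar Y,\Lambda_m)
\]
is surjective. Proposition \ref{prop:killed} then shows that $e$ vanishes on $\rH^{dn}(\bar Y,\Lambda_m)$ for all $m$, and hence on $\rH^{dn}(\bar Y,\bQ_p)$.

Now choose a non-zero $a\in\rH^n(X,\bQ_p)$. By Lemma \ref{lemma:top} the class $b:=a^{\otimes d}$ in $\rH^{dn}(X^d,\bQ_p)$ is non-zero, and satisfies $\sigma^\ast b=\sgn(\sigma)^nb$ for all $\sigma\in\fS_d$. We find
\[
	d!\cdot\varphi^\ast b=\varphi^\ast(eb)=e(\varphi^\ast b)=0,
\]
which contradicts Lemma \ref{lemma:injective}. Therefore $d\leq s$.
\end{proof}

\section{Deformations of curves on a K3 surface}

In this section $X$ is any K3 surface over $k$, and $\Lambda$ is either $k$ or a complete discrete valuation ring with residue field $k$. Let $\fX$ be a smooth projective scheme over $\Lambda$ with special fiber $X$, and let $\cL$ be a line bundle on $\fX$ with restriction $L$ to $X$.

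\subsection{The spaces $V_g$}\label{sec:moduli}
Let $T$ be a $\Lambda$-scheme, let $D\to T$ be a smooth proper family of connected curves of genus $g$, and let $f\colon D\to\fX_T$ be a finite $T$-morphism. The sheaf $f_\ast\cO_D$ is flat over $T$, and on each fiber it is a pure one-dimensional sheaf on a smooth surface. Locally on $\fX_T$ it is therefore the cokernel of a square matrix that is injective on each fiber. The determinants of these matrices define a relative effective Cartier divisor $\Div(f)$, see \cite[\S~5.3]{GIT}. Its formation is local on $\fX_T$ and commutes with base change. Over a geometric point it is the cycle $f_\ast[D]$.

We denote by $V_g(\fX,\cL)$ the stack of pairs $(D,f)$ such that on every geometric fiber $\Div(f)$ is reduced and belongs to $|\cL|$. Reducedness means that $f$ is birational onto its image. Both conditions are open, the second because $\Pic_{\fX/\Lambda}$ is unramified. So $V_g(\fX,\cL)$ is open in the stack of stable maps of the appropriate degree, and is of finite type over $\Lambda$ by \cite{AbramovichOort}. Its objects have no non-trivial automorphisms, not even infinitesimal ones, and hence it is an algebraic space. Its special fiber is $V_g(X,L)$.

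\subsection{Local equations}

\begin{proposition}\label{prop:equations}
The complete local ring of $V_g(\fX,\cL)$ at a closed point of the special fiber is of the form $\Lambda[[t_1,\ldots,t_{g+b}]]/(h_1,\ldots,h_b)$ for some $b\geq 0$.
\end{proposition}

\begin{proof}
Let $f\colon D\to X$ be the point, and $C$ the image of $f$. Since $f$ is birational onto $C$, the map $df\colon T_D\to f^\ast T_X$ is injective. Its cokernel $N$, which may have torsion, satisfies
\[
	\chi(N)=(2-2g)-(3-3g)=g-1.
\]
The tangent space to the deformation functor of $(D,f)$ is $\rH^0(D,N)$. We will show that there is a complete obstruction theory with values in a hyperplane of $\rH^1(D,N)$. The proposition then follows, with $b=h^1(N)-1$.

Let $A'\to A$ be a surjection of Artinian local $\Lambda$-algebras with residue field $k$, whose kernel $I$ is killed by the maximal ideal. Let $f_A\colon D_A\to\fX_A$ be a deformation of $f$. For $U\subset X$ open, let $\cT(U)$ be the set of isomorphism classes of lifts to $A'$ of the restriction of $(D_A,f_A)$ to $f^{-1}(U)$. These lifts have no automorphisms because $df$ is injective, so $\cT$ is a sheaf. If $U$ is affine then so is $f^{-1}(U)$, and by smoothness $\cT(U)$ is a torsor under $\rH^0(f^{-1}(U),N)\otimes I$. Thus $\cT$ is a torsor under $f_\ast N\otimes I$. Its class
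\[
	o\in\rH^1(D,N)\otimes I
\]
is the obstruction to lifting $(D_A,f_A)$.

In the same way, the local lifts of the relative Cartier divisor $C_A:=\Div(f_A)$ form a torsor $\cT'$ under $\cO_C(C)\otimes I$. Applied to first-order deformations, the construction $\Div$ gives a $k$-linear map of sheaves
\[
	u\colon f_\ast N\longrightarrow\cO_C(C).
\]
Applied to lifts to $A'$ it gives a map $\cT\to\cT'$, which by functoriality is equivariant with respect to $u\otimes 1$. Hence $\rH^1(u)\otimes 1$ sends $o$ to the class of $\cT'$.

We claim that $\cT'$ is trivial. Since $\rH^1(X,\cO_X)=0$, the two lifts $\cO(C_A)$ and $\cL_A$ of $L$ are isomorphic. Since $C$ is integral we have $\rH^1(X,L^{-1})=0$, and so $\rH^1(X,L)=0$ by duality. The section of $\cL_A$ defining $C_A$ therefore lifts to a section of $\cL_{A'}$, which proves the claim. We conclude that $o$ lies in $(\ker\rH^1(u))\otimes I$.

Away from the singular points of $C$ the map $f$ is a closed immersion, and there $u$ is an isomorphism. The kernel and cokernel of $u$ thus have finite support, so $\rH^1(u)$ is surjective. Its target $\rH^1(C,\cO_C(C))=\rH^1(C,\omega_C)$ is one-dimensional. Hence $\ker\rH^1(u)$ is a hyperplane, as required.
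\end{proof}

\section{Strata and lifts}

\subsection{Purity}
Let $V$ be a scheme or algebraic space of finite type over $k$, with absolute Frobenius $F$. Let $E$ be a vector bundle on $V$ equipped with a map $\Phi\colon F^\ast E\to E$. For $v\in V(k)$, write $s(v)$ for the $\bF_p$-dimension of the space of fixed vectors of the $p$-linear endomorphism $\Phi_v$ of $E_v$. Then $s(v)$ is at most the rank of $E$, and it vanishes if and only if $\Phi_v$ is nilpotent.

We will apply this to $E=\rR^1\pi_\ast\cO_\cC$, for a flat proper family of curves $\pi\colon\cC\to V$ for which this sheaf is locally free. In that case the Artin--Schreier sequence shows that $s(v)=s(\cC_v)$.

\begin{lemma}\label{lemma:purity}
The function $s$ is lower semi-continuous. If $V$ is irreducible, then the locus $Z$ where $s$ is less than its generic value is empty or of pure codimension~$1$.
\end{lemma}

\begin{proof}
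The assertions are \'etale local, so we may assume that $V$ is a scheme. The fixed vectors form a closed subscheme $G$ of the total space of $E$. It is locally defined by a system of equations $x=Ax^{(p)}$, whose Jacobian matrix is the identity. So $G\to V$ is affine and \'etale, and its fiber over $v$ has $p^{s(v)}$ points. For such a map the number of points in a fiber is lower semi-continuous, and it is locally constant if and only if the map is finite \cite[18.2.8, 18.2.9]{EGA}.

Suppose that $Z$ has a component of codimension at least $2$. After shrinking and normalizing, we may assume that $V$ is affine, normal and irreducible, and that $Z$ is non-empty of codimension at least $2$. The restriction $G^\circ$ of $G$ to $V\setminus Z$ is finite \'etale. Let $G'$ be the normalization of $V$ in $G^\circ$. The complement of $G^\circ$ in the normal scheme $G'$ has codimension at least $2$, and $G$ is affine, so the inclusion $G^\circ\to G$ extends to a map $G'\to G$. Its image is closed because $G'$ is finite over $V$, and it contains the dense subset $G^\circ$. Hence $G'\to G$ is surjective and $G$ is finite over $V$. But then $s$ is constant, a contradiction.
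\end{proof}

\begin{lemma}\label{lemma:strata}
Assume that $V$ has pure dimension $r$ and that $E$ has rank $r$. Let $Z_j\subset V$ be the closed subset where $s\leq j$, and assume that $\dim Z_j\leq j$ for all $j\geq 0$. Then for $0\leq j\leq r$ the set $Z_j$ is empty or of pure dimension $j$, and $s=j$ on a dense open subset of $Z_j$.
\end{lemma}

\begin{proof}
We use descending induction, starting from $Z_r=V$. Assume that $Z_j$ has pure dimension $j\geq 1$. As $\dim Z_{j-1}<j$, the generic value of $s$ on every component of $Z_j$ is $j$. By Lemma \ref{lemma:purity}, the intersection of $Z_{j-1}$ with each of these components is empty or of pure dimension $j-1$.
\end{proof}

\subsection{Proofs of Theorems \ref{bigthm:severi} and \ref{bigthm:lifting}}
From here on $X$ is an ordinary K3 surface over $k$.

\begin{proof}[Proof of Theorem \ref{bigthm:severi}]
Let $Z_j\subset V_g(X,L)$ be the locus where $s(D)\leq j$. It is closed by Lemma \ref{lemma:purity}. Let $V$ be an irreducible affine variety that is \'etale over a component of $Z_j$. The universal curve over $V$ and its map to $X$ satisfy the hypotheses of Theorem \ref{bigthm:inequality}, since a point of $V_g(X,L)$ is determined by its image curve. This shows that $\dim Z_j\leq j$.

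In particular $V_g(X,L)=Z_g$ has dimension at most $g$. By Proposition \ref{prop:equations} with $\Lambda=k$, it is then a local complete intersection of pure dimension $g$. The remaining assertions follow from Lemma \ref{lemma:strata}.
\end{proof}

Theorem \ref{bigthm:lifting} is the case $\fX=X_\can$ of the following statement. It applies to every curve on $X$, because all line bundles extend to $X_\can$ by \cite[Prop.~1.8]{Nygaard}.

\begin{theorem}\label{thm:flat}
Let $\Lambda$ be a complete discrete valuation ring with residue field $k$, let $\fX$ be a smooth projective lift of $X$ over $\Lambda$, and let $\cL$ be a line bundle on $\fX$. Then $V_g(\fX,\cL)$ is flat over $\Lambda$. Every closed point of its special fiber is the reduction of a point with values in a discrete valuation ring that is finite and flat over $\Lambda$.
\end{theorem}

\begin{proof}
Let $\varpi\in\Lambda$ be a uniformizer, and let
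\[
	R=\Lambda[[t_1,\ldots,t_{g+b}]]/(h_1,\ldots,h_b)
\]
be the complete local ring at a closed point of the special fiber, as in Proposition~\ref{prop:equations}. By Theorem \ref{bigthm:severi} the ring $R/\varpi R$ has dimension $g$. We can therefore extend $h_1,\ldots,h_b,\varpi$ by elements $y_1,\ldots,y_g$ to a system of parameters of the power series ring. This system is a regular sequence in any order. It follows that $R$ is flat over $\Lambda$, and that $R/(y_1,\ldots,y_g)$ is non-zero, finite and flat over $\Lambda$. The normalization of the quotient of the latter ring by a minimal prime is the required discrete valuation ring.
\end{proof}

\begin{remark}
If $X$ and $L$ are defined over $\bF_q$, then $V_g(X_\can,L_\can)$ is defined and flat over $W(\bF_q)$. Every integral curve on $X_{\bar\bF_q}$ therefore lifts over the ring of integers of a $p$-adic field. In particular, the complex K3 surface attached to $X$ in \cite{Taelman} contains an integral curve of the same class and the same geometric genus.
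\end{remark}

\subsection{Complete linear systems}
Let $L$ be a non-trivial effective line bundle on $X$. Write $P:=|L|\cong\bP^r$, and let $\pi\colon\cC\to P$ be the universal divisor. Its ideal sheaf in $X\times P$ is $L^{-1}\boxtimes\cO_P(-1)$. Since $\rH^1(X,\cO_X)=0$, the sheaf $E:=\rR^1\pi_\ast\cO_\cC$ sits in an exact sequence
\[
	0\longrightarrow E\longrightarrow\rH^2(X,L^{-1})\otimes\cO_P(-1)\longrightarrow\rH^2(X,\cO_X)\otimes\cO_P\longrightarrow 0.
\]
By duality $\rH^2(X,L^{-1})$ has dimension $r+1$. So $E$ is locally free of rank $r$, and
\begin{equation}\label{eq:chern}
	\deg c_r(E)=(-1)^r(r+1).
\end{equation}
Let $Z_j\subset P$ be the closed set of divisors of $p$-rank at most $j$.

\begin{lemma}\label{lemma:linear-bound}
We have $\dim Z_j\leq j$.
\end{lemma}

\begin{proof}
Let $C=\sum m_iC_i$ be a point of $Z_j$, where the $C_i$ are distinct integral curves. Let $D_i$ be the normalization of $C_i$, of genus $g_i$ and $p$-rank $j_i$. Write $\nu\colon\coprod D_i\to C$ for the natural map. The cokernel of the injection $\bF_p\to\nu_\ast\bF_p$ has finite support. Hence $\rH^1(C,\bF_p)$ surjects onto $\bigoplus\rH^1(D_i,\bF_p)$, and $\sum j_i\leq j$.

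The degrees of the $C_i$ are bounded, so the collection $(m_i,\cO(C_i),g_i,j_i)_i$ takes only finitely many values as $C$ varies. For a given value, $C$ lies in the image of the product of the loci $s\leq j_i$ in the spaces $V_{g_i}(X,\cO(C_i))$. By Theorem \ref{bigthm:severi} this product has dimension $\sum j_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bigthm:linear}]
By Lemmas \ref{lemma:strata} and \ref{lemma:linear-bound}, each $Z_j$ is empty or of pure dimension $j$, with $p$-rank $j$ on a dense open subset. It remains to construct an effective zero-cycle of the stated degree with support $Z_0$. This will also show that $Z_0$, and hence every $Z_j$, is non-empty.

Let $\cH\to P$ be the vector bundle of maps $F^\ast E\to E$, of which Frobenius is a section $\Phi\colon P\to\cH$. Let $q\colon B\to P$ be the bundle of complete flags $0=E_0\subset\cdots\subset E_r=q^\ast E$. Let $\cN\subset q^\ast\cH$ be the sub-bundle of maps sending $F^\ast E_i$ into $E_{i-1}$ for all $i$. Its total space is irreducible of dimension $r+2\binom{r}{2}=r^2$.

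The projection $\mu\colon\cN\to\cH$ is proper, and its image is the locus $\Nil$ of nilpotent $p$-linear maps. A nilpotent map with non-zero $(r-1)$-th power admits exactly one such flag. So $\mu$ is generically finite onto $\Nil$, and $\mu_\ast[\cN]$ is a positive multiple of $[\Nil]$. The section $\Phi$ is a regular embedding of codimension $r^2$, and $\Phi^{-1}(\Nil)=Z_0$ is finite. By \cite[Prop.~7.1]{Fulton}, the intersection
\[
	z:=\Phi^!\mu_\ast[\cN]
\]
is an effective zero-cycle with support $Z_0$.

By \cite[Thm.~6.2]{Fulton}, the degree of $z$ is the degree of the top Chern class of $q^\ast\cH/\cN$ on $B$. Put $x_i:=c_1(E_i/E_{i-1})$. The Chern roots of $q^\ast\cH/\cN$ are the $x_j-px_i$ with $i\leq j$, so its top Chern class is
\[
	(1-p)^r\,q^\ast c_r(E)\cdot\prod_{i<j}(x_j-px_i).
\]
The relative tangent bundle of $q$ has Chern roots $x_j-x_i$ with $i<j$. The degree of the last product on a fiber of $q$ is therefore
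\[
	\sum_{w\in\fS_r}w\Big(\prod_{i<j}\frac{x_j-px_i}{x_j-x_i}\Big)=\prod_{i=1}^r\frac{p^i-1}{p-1},
\]
where the equality is \cite[III, (1.4)]{Macdonald}. Together with (\ref{eq:chern}) this gives
\[
	\deg z=(r+1)\prod_{i=1}^r(p^i-1).\qedhere
\]
\end{proof}

\end{document}
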